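\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{corr*}{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmq}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
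\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\title{Zariski K3 Surfaces in Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Zariski surface is the image of the plane under a purely inseparable rational
map of degree $p$. Katsura and Sch\"utt asked whether all supersingular K3
surfaces, or at least all supersingular Kummer surfaces, are of this kind. We
answer both questions in the negative. For large $p$ we determine the Zariski K3
surfaces up to a bounded number of exceptions, and we show that for a set of
primes of positive density there are none. This is done by studying the
singularities of $p$-closed foliations.
\end{abstract}

\section*{Introduction}

Unirational K3 surfaces in positive characteristic have been investigated since
the examples of Artin \cite{Ar74} and Shioda \cite{Sh74}. Let $k$ be an
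algebraically closed field of characteristic $p>0$. A unirational K3 surface $X$
over $k$ is \textbf{supersingular}, which means that its N\'eron--Severi lattice
has rank $22$. The discriminant of this lattice is $-p^{2\sigma}$, where
$\sigma\in\{1,\dots,10\}$ is the \textbf{Artin invariant}. For odd $p$ the
surfaces with Artin invariant $\sigma$ depend on $\sigma-1$ moduli. There is just
one with $\sigma=1$, and those with $\sigma\le2$ are exactly the supersingular
Kummer surfaces \cite{Og79,Og83}.

Artin, Rudakov, Shafarevich and Shioda conjectured that conversely every
supersingular K3 surface is unirational. Shioda \cite{Sh77} proved this for Kummer
surfaces. The general argument proposed in \cite{Li} is incomplete \cite{BL}, but
Zou \cite{Zou} has recently established the conjecture for $\sigma\le9$.

The simplest way for a non-rational surface $X$ to be unirational is to admit a
dominant rational map
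\[
\bP^2\dashrightarrow X\qquad\text{which is purely inseparable of degree }p.
\]
One then calls $X$ a \textbf{Zariski surface}. In \cite[Question 1.2]{KS} Katsura
and Sch\"utt ask whether every supersingular K3 surface is a Zariski surface, and
in particular whether this is so for every supersingular Kummer surface. The
results known so far all point in this direction. For $p=2$ the first question has
a positive answer by Rudakov and Shafarevich \cite{RS78}. For odd
$p\not\equiv1\bmod12$ the second one has a positive answer by
\cite[Theorem 1.3]{KS}, which extends work of Katsura \cite{Ka}. Further examples,
with $\sigma=2$ for $p\equiv2,3\bmod5$ and with $\sigma=3$ for
$p\equiv3,5\bmod7$, are provided by \cite[Theorem 1.4]{KS}. As far as we know, no
supersingular K3 surface has been shown \emph{not} to be a Zariski surface.

Our main result says that for large $p$ the known list is nearly complete.

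\begin{thm*}[=Theorem~\ref{Main}]
There are an integer $p_0$ and finitely many K3 surfaces over number fields such
that every Zariski K3 surface $X$ in characteristic $p\ge p_0$ satisfies one of the
following:
\begin{enumerate}
\item $\sigma(X)\le2$ and $p\not\equiv1\bmod12$;
\item $\sigma(X)=1$ and $p\not\equiv1\bmod120$;
\item $X$ is a reduction of one of these finitely many surfaces.
\end{enumerate}
\end{thm*}

Both questions therefore have a negative answer, and the congruence condition of
Katsura and Sch\"utt is sharp for large $p$:

\begin{corr*}[=Corollary~\ref{Count}]
There is a constant $n_0$ such that the following holds for $p\ge p_0$. If
$p\not\equiv1\bmod12$, the Zariski K3 surfaces over $k$ are the supersingular
Kummer surfaces and at most $n_0$ others. If $p\equiv1\bmod12$, there are at most
$n_0$ Zariski K3 surfaces over $k$.
\end{corr*}

Combined with \cite{Zou}, this shows that for $p\ge p_0$ and $3\le\sigma\le9$ all
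but finitely many K3 surfaces of Artin invariant $\sigma$ are unirational without
being Zariski surfaces. Even the surface with $\sigma=1$ need not be a Zariski
surface:

\begin{corr*}[=Corollary~\ref{None}]
There is a set of primes $p$ of positive density such that no K3 surface in
characteristic $p$ is a Zariski surface.
\end{corr*}

Let us describe the method. A Zariski K3 surface carries a $p$-closed foliation
with rational quotient. If the canonical class $L$ of the foliation is not big, we
are led in \S~\ref{sec:NotBig} to generalized Kummer surfaces and isotrivial
elliptic fibrations, the constructions of \cite{Ka,KS}. This part is related to
Matsumoto's study \cite{Mat} of global vector fields on K3 surfaces with rational
double points.

The difficulty lies in the case where $L$ is big, since a priori nothing bounds
the foliation. In \S~\ref{sec:Sing} we show that rationality of the quotient forces
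all but a bounded number of singular points to be radial. Over $\C$ the Baum--Bott
formula would now bound the number of radial points, but in characteristic $p$ it
only gives a congruence. In \S~\ref{sec:Radial} we replace it by a differential
operator which annihilates the foliation and which we construct by Reider's method
\cite{Re}. This bounds $L^2$ independently of $p$. We can then pass to
characteristic zero in \S~\ref{sec:Zero} and apply the classification of foliations
due to Brunella, McQuillan and Mendes.

This last step makes $p_0$ and $n_0$ ineffective. Our results do not concern
parametrizations of degree larger than $p$, and so they leave the unirationality
conjecture for $\sigma=10$ open.

\section*{Notation}

\begin{itemize}
\item The field $k$ is algebraically closed of characteristic $p$. From
\S~\ref{ssec:Facts} on we assume $p\ge29$.
\item We write $T_S$ and $\Omega_S$ for the tangent and cotangent sheaf of a
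surface $S$. Line bundles and their classes are denoted by the same letter.
\item On a K3 surface $X$ we fix a nonzero $2$-form $\omega$, which identifies
$T_X$ with $\Omega_X$. We let $\cE\subset\End(T_X)$ be the bundle of traceless
endomorphisms.
\item A quantity is \textbf{bounded} if its absolute value is at most a constant
which does not depend on $p$, on $k$, on the surface or on the foliation.
\end{itemize}

\section{Zariski Surfaces and Foliations}

\subsection{The Quotient by a Foliation}

We recall some material from \cite{RS76,Ek}. A \textbf{foliation} on a normal
surface $S$ is a saturated subsheaf $\cF\subset T_S$ of rank one. It induces a
foliation, again denoted by $\cF$, on every normal birational model. Its canonical
class $K_\cF$ is the dual of $\cF$. The foliation is \textbf{$p$-closed} if it is
stable under $D\mapsto D^p$. In that case the functions killed by $\cF$ form a
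subfield of $k(S)$ of index $p$ which contains $k(S)^p$, and every such subfield
arises in this way. There is a corresponding finite morphism $\pi:S\to Z=S/\cF$ to
a normal surface, and in codimension one there is a canonical isomorphism
\begin{equation}\label{eqn:Can}
\pi^*K_Z\simeq K_S+(p-1)K_\cF .
\end{equation}

Let $S$ be smooth and projective. At a point $q$ with maximal ideal $\fm=(x,y)$
choose a generator $D$ of $\cF$ and put $I=I_q=(Dx,Dy)$. The point is
\textbf{singular} if $I\subset\fm$. We write $\mu(q)$ for the colength of $I$ and
$\nu(q)$ for its order. A singular point is \textbf{radial} if the linear part of
$D$ is a nonzero multiple of $x\partial_x+y\partial_y$; then $I=\fm$. Computing
$c_2(T_S\otimes K_\cF)$ gives
\begin{equation}\label{eqn:Count}
\sum_q\mu(q)=c_2(S)-K_S\cdot K_\cF+K_\cF^2 .
\end{equation}
If $\cF$ is $p$-closed and the linear part of $D$ at a singular point is not
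nilpotent, then in suitable formal coordinates $\cF$ is generated by
$\alpha x\partial_x+\beta y\partial_y$ with $\alpha,\beta\in k^*$
\cite[Theorem 2]{RS76}.

A \textbf{Zariski pair} $(X,\cF)$ is a K3 surface together with a $p$-closed
foliation such that $Z=X/\cF$ is rational. Such an $X$ is unirational, hence
supersingular \cite{Sh74}. Every Zariski K3 surface is part of a Zariski pair: if
$k(X)\subset k(x,y)$ is purely inseparable of degree $p$, use the subfield
$k(x^p,y^p)$ of $k(X)$. For a Zariski pair we always put
\[
L:=K_\cF\in\NS(X).
\]

\subsection{Some Facts on K3 Surfaces}\label{ssec:Facts}

Let $X$ be a K3 surface over $k$, where now $p\ge29$. Our general reference is
\cite{Hu}.

\begin{itemize}
\item[(K1)] Every irreducible curve has square at least $-2$. Inside the positive
cone the nef cone is locally polyhedral, and its walls are given by the
$(-2)$-curves. A nonzero nef integral class of square $0$ is a multiple of the
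fiber class of an elliptic fibration; quasi-elliptic fibrations do not occur. Three
times an ample class is very ample.
\item[(K2)] A negative definite configuration $\Gamma$ of curves is a union of
Dynkin diagrams of total rank at most $21$. Its discriminant is thus at most
$2^{21}$ and prime to $p$. It contracts to rational double points which are
quotient singularities by groups of order prime to $p$ \cite{Ar77}. Vector fields
on such singularities lift to the minimal resolution \cite{Wa}. Since $X$ has no
nonzero vector field \cite{RS76}, we get
\[
H^0(X-\Gamma,T_X)=H^0(X-\Gamma,\Omega_X)=0 .
\]
\item[(K3)] If $X$ is supersingular, the intersection form on $\NS(X)/p\NS(X)$ has
rank $22-2\sigma\le20$ \cite{Ar74,Og79}. So a sublattice whose discriminant is
prime to $p$ has rank at most $22-2\sigma$.
\end{itemize}

\subsection{The Main Theorem and Its Consequences}

\begin{thm}\label{Main}
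There are an integer $p_0$, a number field $\mathbb K$, an integer $n\ge1$ and
smooth projective families $\cX_1,\dots,\cX_r$ of K3 surfaces over
$\cO_{\mathbb K}[1/n]$ with the following property. Every Zariski K3 surface $X$ in
characteristic $p\ge p_0$ satisfies one of the following:
\begin{enumerate}
\item $\sigma(X)\le2$ and $p\not\equiv1\bmod12$;
\item $\sigma(X)=1$ and $p\not\equiv1\bmod120$;
\item $X\simeq\cX_i\otimes k$ for some $i$ and some homomorphism
$\cO_{\mathbb K}[1/n]\to k$.
\end{enumerate}
\end{thm}

The proof occupies the remaining sections. The first two cases come from
Propositions~\ref{CaseZero} and \ref{CaseElliptic}, and the third from
Propositions~\ref{Bound} and \ref{Rigid}. We first draw the consequences.

\begin{corr}\label{Count}
Let $p\ge p_0$ and $n_0=1+r[\mathbb K:\Q]$. If $p\not\equiv1\bmod12$, the Zariski
K3 surfaces over $k$ are the supersingular Kummer surfaces and at most $n_0$
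others. If $p\equiv1\bmod12$, there are at most $n_0$ Zariski K3 surfaces over $k$.
In particular, all supersingular Kummer surfaces over $k$ are Zariski surfaces if
and only if $p\not\equiv1\bmod12$.
\end{corr}

\begin{proof}
Cases 2 and 3 account for at most $n_0$ surfaces. For $p\not\equiv1\bmod12$ all
supersingular Kummer surfaces are Zariski surfaces by \cite[Theorem 1.3]{KS}. For
the last statement, note that there are infinitely many surfaces with $\sigma=2$.
\end{proof}

\begin{corr}\label{None}
There is a set of primes $p$ of positive density such that no K3 surface in
characteristic $p$ is a Zariski surface.
\end{corr}

\begin{proof}
By Bogomolov and Zarhin \cite{BZ}, a K3 surface over a number field has, after a
finite extension, ordinary reduction at a set of places of density one. So we may
enlarge $\mathbb K$ to a Galois extension of $\Q$ containing the $120$-th roots of
unity over which this holds for all $\cX_i$. Take the primes $p\ge p_0$ which split
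completely in $\mathbb K$, and discard the set of density zero lying below a place
where some $\cX_i$ does not have ordinary reduction. For the remaining primes
$p\equiv1\bmod120$, and no fiber of any $\cX_i$ is supersingular.
\end{proof}

\section{The Canonical Class of the Foliation}\label{sec:NotBig}

\subsection{Semistability}

The following argument uses bend-and-break on the quotient by a foliation, as in
the work of Miyaoka and Shepherd-Barron \cite{SB}; compare also \cite{La}.

\begin{lemma}\label{Semistable}
On a supersingular K3 surface $X$ the bundles $T_X$ and $\cE$ are slope semistable
for every polarization.
\end{lemma}

\begin{proof}
Suppose that a foliation $\cG$ has positive degree on some ample class. The $p$-th
power map gives a linear map $\cG^{\otimes p}\to T_X/\cG\subset\cG^{-1}$. It
vanishes for degree reasons, so $\cG$ is $p$-closed.

There is an extremal class $e$ of the nef cone with $\cG\cdot e>0$. If $e^2>0$,
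then $e$ is orthogonal to $21$ independent $(-2)$-curves, which contradicts (K2)
and (K3). So $e^2=0$, and we can choose an ample $\Q$-divisor $H$ close to $e$ with
\[
\cG\cdot H>0,\qquad 32H^2<(\cG\cdot H)^2 .
\]
Let $\pi:X\to X/\cG$ be the quotient and write $H=\pi^*H'$. A general curve $C$ in
a large multiple of $H'$ lies in the smooth locus, and the canonical class is
negative on it by \eqref{eqn:Can}. By the theorem of Miyaoka and Mori
\cite[II.5.8]{Ko}, every point of $C$ lies on a rational curve of $H'$-degree at
most $4H^2/((p-1)\cG\cdot H)$. The reduced preimage $R$ of such a curve is rational
and satisfies $H\cdot R\le8H^2/(\cG\cdot H)$. The Hodge index theorem gives
$R^2<2$. So $R$ is a $(-2)$-curve or a singular fiber of an elliptic fibration.
Below a given degree there are only finitely many such curves, and they cannot
cover $\pi^{-1}(C)$ for general $C$. Hence $T_X$ is semistable.

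Since $\cE$ is self-dual of rank $3$, it remains to exclude a line bundle
$M\subset\cE$ of positive degree. The corresponding traceless map
$T_X\to T_X\otimes M^{-1}$ has determinant in $H^0(M^{-2})=0$, so it is nilpotent.
If $\cG$ is its kernel, we get a nonzero map $T_X/\cG\to\cG\otimes M^{-1}$. Then
$2\deg\cG\ge\deg M>0$, a contradiction.
\end{proof}

\subsection{The Zariski Decomposition}

Let $(X,\cF)$ be a Zariski pair. By Lemma~\ref{Semistable} the class $L$ is
pseudo-effective. We write its Zariski decomposition as
\[
L=P+N .
\]
Here $P$ is nef, and $N$ is an effective $\Q$-divisor whose support is negative
definite and orthogonal to $P$.

Let $R$ be a $(-2)$-curve. The map $\Omega_X|_R\to L|_R$ is nonzero and vanishes at
the singular points of $\cF$ on $R$. As $\Omega_X|_R$ is an extension of $\cO(-2)$
by $\cO(2)$, its quotient line bundles have degree at least $-2$. Hence
\begin{equation}\label{eqn:OnR}
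0\le\#\{\text{singular points on }R\}\le L\cdot R+2 .
\end{equation}
In particular $N\cdot R\ge-2$ for every component $R$ of $N$. Therefore
$N\le N_0$, where $N_0$ is supported on $\Supp N$ and has degree $-2$ on each
component. By (K2), \emph{the coefficients of $N$ and their denominators are
bounded}.

\subsection{The Case $P=0$: Generalized Kummer Surfaces}

\begin{prop}\label{CaseZero}
If $P=0$, then case 1 or case 2 of Theorem~\ref{Main} holds.
\end{prop}

\begin{proof}
The restriction of $L$ to $X^\circ=X-\Supp N$ is torsion. Its order $m$ divides the
discriminant of $\Supp N$, so it is prime to $p$. Let $X^c$ be the contraction of
$\Supp N$, and let $Y\to X^c$ be the normal cyclic cover of degree $m$ which is
\'etale over $X^\circ$ and trivializes $L$ there. By (K2) the surface $Y$ has only
rational double points, and its canonical class is trivial. Over $X^\circ$ the
foliation is generated by a vector field $D$, on which the covering group $G$ acts
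through a faithful character. Again by (K2), the resolution of $Y$ cannot be a K3
surface. So it is an abelian surface, and it coincides with $Y$.

The quotient $Y'=Y/\cF$ is abelian as well, and $Z$ is birational to $Y'/G$. By
\eqref{eqn:Can} the $2$-form of $Y'$ pulls back to a multiple of
$\omega\otimes D^{1-p}$. If $p\equiv1\bmod m$, this form is $G$-invariant and gives
a regular $2$-form on a resolution of $Z$, which is absurd. So
$p\not\equiv1\bmod m$, and in particular $m\ge3$.

All nontrivial elements of $G$ have finitely many fixed points and preserve
$\omega$. They have fixed points, since otherwise they would act on $H^*(Y,\Q_\ell)$
with Lefschetz number $0$, so that their linear part would fix a curve, have
tangent eigenvalues $1,1$, and be trivial; and a translation does not act
faithfully on $D$. Hence the eigenvalues of a generator on $H^1(Y,\Q_\ell)$ are
primitive $m$-th roots of unity. This leaves two possibilities:
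\begin{center}
\begin{tabular}{c|c|c}
$m$ & $\dim H^2(Y,\Q_\ell)^G$ & rank of $\Supp N$\\ \hline
$3,4,6$ & $4$ & $18$\\
$5,8,10,12$ & $2$ & $20$
\end{tabular}
\end{center}
By (K3) we have $\sigma\le2$ in the first row and $\sigma=1$ in the second.
\end{proof}

\subsection{The Case $P\ne0$, $P^2=0$: Isotrivial Fibrations}

\begin{prop}\label{CaseElliptic}
If $P\neq0$ and $P^2=0$, then case 1 of Theorem~\ref{Main} holds.
\end{prop}

\begin{proof}
By (K1), $P$ is a multiple of the fiber class $F$ of an elliptic fibration, and
$L\cdot F=0$. Let $s$ be a coordinate on the base and $X_\eta$ the generic fiber.

If $\cF$ is tangent to the fibers, then $k(Z)=k(X)^p\,k(s)$ is the function field
of the Frobenius pull-back of $X_\eta$ over $k(s)$. If not, $ds$ gives a nonzero
section of the degree zero bundle $L|_{X_\eta}$. Then $\cF$ is generated on
$X_\eta$ by a regular vector field $D$ with $Ds=1$, and $D^p=0$. So
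$\cO_{X_\eta}=\bigoplus_{i<p}s^i\ker D$, and $X_\eta$ is the base change of a
smooth genus one curve over $k(s^p)$ with function field $k(Z)$.

Passing to the Jacobian fibration does not change $\chi(\cO)$ \cite[Ch.~V]{CD}. In
both cases we thus obtain an elliptic surface $J_1$ over $\bP^1$ with a section,
and its Frobenius pull-back $J_2$, such that
\[
\{\chi(\cO_{J_1}),\chi(\cO_{J_2})\}=\{1,2\}.
\]
One of the two is the Jacobian of $X$. From $p\deg j(J_1)=\deg j(J_2)\le24$ we see
that $j$ is constant.

So $J_1$ is the twist of a constant curve by a rational function $a$ modulo $m$-th
powers, where $m\in\{2,4,6\}$ is the order of the automorphism group. Let
$m_v\in\{0,\dots,m-1\}$ be the valuations of $a$ modulo $m$. The singular fibers
are additive and lie at the points with $m_v\neq0$, and
$\chi(\cO_{J_1})=\sum m_v/m$. For $J_2$ one multiplies the $m_v$ by $p$ modulo $m$.
As the two values of $\chi$ differ, $m\in\{4,6\}$ and $p\equiv-1\bmod m$. The sum
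of the two values, which is $3$, is then the number of singular fibers. So $X$ has
exactly three singular fibers, all additive. They give a root lattice of rank
$24-2\cdot3=18$, and $\sigma\le2$ by (K3).
\end{proof}

\section{The Singular Points}\label{sec:Sing}

\subsection{A Global Inequality}

Let $q$ be a point of a smooth surface with a foliation, and let $D$, $\fm$, $I$ be
as before. Let $v$ be a divisorial valuation centered at $q$. Along the
corresponding prime divisor, let $a(v)$ be the order of vanishing of the vector
field $D$, and $\kappa(v)$ that of $dx\wedge dy$. A regular vector field lowers $v$
by at most one. Therefore
\begin{equation}\label{eqn:Basic}
a(v)\le v(Dh)-v(h)+1\qquad\text{for all functions }h\neq0 .
\end{equation}
Taking $h=x$ and $h=y$ gives
\begin{equation}\label{eqn:Basic2}
a(v)\le v(I)-v(\fm)+1\le v(I).
\end{equation}
In particular $a(v)\le0$ if $q$ is not singular.

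Let $\Phi$ be a $\Q$-divisor supported over $q$ on some sequence of point blow-ups.
We call $\Phi$ \textbf{admissible} if
\[
v(\Phi)\ge a(v)-\frac{\kappa(v)}{p-1}\qquad\text{for all $v$ centered at $q$},
\]
and we call $\delta(\Phi)=\mu(q)+\Phi^2$ its \textbf{defect}. For example, the
divisor of $I$ is admissible. Its defect is zero, because $I$ is a complete
intersection.

\begin{lemma}\label{Volume}
Let $(X,\cF)$ be a Zariski pair and $S\to X$ a sequence of point blow-ups. Let $A$
be a big $\Q$-divisor on $S$ such that $K_\cF-A$ is $\Q$-linearly equivalent to an
effective divisor. Choose an admissible $\Phi_q$ at each singular point $q\in S$.
Then $A^2+\sum\Phi_q^2\le0$.
\end{lemma}

\begin{proof}
Suppose not. On a common blow-up, $A-\sum\Phi_q$ has positive square and positive
degree on the pull-back of an ample class, so a multiple of it is effective. We get
$m>0$ and a nonzero $t\in H^0(S,mK_\cF)$ with $v(t)\ge m\,v(\Phi_q)$ for all $v$
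centered at a singular point $q$.

Let $Z'$ be a resolution of $Z$ and $S'$ its normalization in $k(X)$. View
$\omega^mt^{p-1}$ as a rational section of $m(K_{S'}+(p-1)K_\cF)$ on $S'$. It is
regular along the prime divisors of $S'$ which are divisors on $S$. Along any other
one, with valuation $v$, its order is at least
\[
m\,\kappa(v)+(p-1)\bigl(v(t)-m\,a(v)\bigr)\ge0 .
\]
By \eqref{eqn:Can} its $p$-th power is a nonzero pluricanonical form on the
rational surface $Z'$, a contradiction.
\end{proof}

If $L^2>0$, we may take $S=X$ and $A=L$. By \eqref{eqn:Count} the lemma then reads
\begin{equation}\label{eqn:Budget}
\sum_q\delta(\Phi_q)\le24 .
\end{equation}

\subsection{Local Estimates}

\begin{lemma}\label{Local}
Let $q$ be a singular point with invariants $\mu,\nu$. There are admissible
divisors with the following defects:
\begin{enumerate}
\item $\delta\ge1/(p-1)$, if $q$ is radial;
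\item $\delta\ge\nu-2$, for any $q$;
\item $\delta\ge\max\bigl(\frac14,\frac12\sqrt\mu-\nu\bigr)$, if $q$ is not radial
and $\nu<p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $f=Dx$ and $g=Dy$. Let $E_0$ be the exceptional curve of the blow-up of $q$; we
use the same letter for its pull-backs. Let $a_0\ge\nu-1$ be the order of $D$ along
$E_0$.

1. We have $a(v)\le1\le v(\fm)\le\kappa(v)$. So $(1-\frac1{p-1})E_0$ is admissible.

2. Add to $a_0E_0$ the divisors of the ideals $I_{q'}$ of the singular points
$q'\in E_0$. The result is admissible by \eqref{eqn:Basic2} applied on the blow-up.
Comparing \eqref{eqn:Count} before and after blowing up gives
$\sum\mu(q')=\mu+1-a_0-a_0^2$. So the defect is $a_0-1\ge\nu-2$.

3. \emph{Suppose first that $\mu=\nu^2$.} Then the forms $f_\nu,g_\nu$ of degree
$\nu$ in $f,g$ are coprime, and $v(I)=\nu\,v(\fm)$ for all $v$. Since $q$ is not
radial, $xg_\nu-yf_\nu\neq0$. So $a_0=\nu-1$, and there are at most $\nu+1$
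singular points on $E_0$. Blow these up, with exceptional curves $E_i$, and put
\[
\Phi=(\nu-\tfrac12)E_0+\tfrac12\sum E_i .
\]
If $v$ is centered at one of these points, then
$a(v)\le(\nu-1)v(\fm)+1\le v(\Phi)$ by \eqref{eqn:Basic2}. For all other $v$ we
have $a(v)\le(\nu-1)v(\fm)$. So $\Phi$ is admissible, and its defect is at least
$(3\nu-2)/4\ge\frac14$.

\emph{Now suppose that $\mu>\nu^2$.} Consider the $\fm$-primary ideal
\[
\fb=I^2+\fm\cdot D(I).
\]
For $h\in I$, \eqref{eqn:Basic} and \eqref{eqn:Basic2} give
$v(Dh)+1\ge a(v)+v(h)\ge2a(v)$. Hence $v(\fb)\ge2a(v)$. Take a sequence of blow-ups
on which $I$ and $\fb$ become the ideals of divisors $G$ and $G'$. Then
$\Phi=\frac12G'$ is admissible.

For a prime exceptional curve $E$ with valuation $v_E$ put $d_E=-G\cdot E$. This is
the degree of $g/f$ on $E$. Put also $n_E=v_E(\fm)$ and $A_E=\kappa(v_E)+1$. If
$\nu_1=\nu,\nu_2,\dots$ are the multiplicities of $I$ at the successive centers, we
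have
\begin{equation}\label{eqn:Rees}
\sum d_Ev_E(I)=\mu=\sum\nu_i^2,\qquad \sum d_En_E=\nu,\qquad
\sum d_E\kappa(v_E)=\sum\nu_i\ge\sqrt\mu .
\end{equation}
We claim that, whenever $d_E>0$,
\begin{equation}\label{eqn:Claim}
v_E(\fb)\le2v_E(I)-(A_E-2n_E).
\end{equation}

For the strict transform of $E_0$ this is clear, as $A_E=2n_E$. For any other $E$
write $v=v_E$, and choose the coordinates so that $v(y)>v(x)=n_E$. Then
$A_E\ge v(x)+v(y)>2n_E$. By \eqref{eqn:Rees} both $n_E$ and $d_E$ are smaller than
$p$. So $z=g/f$ restricts to a nonconstant separable function on $E$, and the form
$dx\wedge dz=z_y\,dx\wedge dy$ has order exactly $n_E-1$ along $E$. The form
$dy\wedge dz=-z_x\,dx\wedge dy$ has order at least $v(y)-1$. Thus
$v(z_x)>v(z_y)=n_E-A_E$. Since $v(f)=v(g)=v(I)$, we obtain
\[
v(Dz)=v(fz_x+gz_y)=v(I)+n_E-A_E .
\]
On the other hand $Dz=(f\,Dg-g\,Df)/f^2$. So one of $Df,Dg$ has valuation at most
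$2v(I)+n_E-A_E$, which proves \eqref{eqn:Claim}.

As $G'\le2G$ and $-G'$ is relatively nef,
\[
-\Phi^2\le-\tfrac12G'\cdot G=\tfrac12\sum d_Ev_E(\fb)
\le\mu-\tfrac12\sum d_E(A_E-2n_E).
\]
By \eqref{eqn:Rees} the last sum is at least $\sqrt\mu-2\nu$. It is also at least
$1$, because $\mu>\nu^2$ forces $d_E>0$ for some $E$ other than the strict
transform of $E_0$.
\end{proof}

\begin{corr}\label{MostlyRadial}
Let $(X,\cF)$ be a Zariski pair with $L^2>0$, and let $w$ be the sum of the $\mu(q)$
over the singular points which are not radial. Then $w\le10^6$ and
$L^2\le24p+10^6$.
\end{corr}

\begin{proof}
We use \eqref{eqn:Budget}. Part 2 of the lemma gives $\nu\le26<p$ at every point.
By part 3 there are at most $96$ points which are not radial, and each has
$\sqrt\mu\le100$. By part 1 there are at most $24(p-1)$ radial points. Finally,
$\sum\mu(q)=L^2+24$.
\end{proof}

\section{Radial Points and Connections}\label{sec:Radial}

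In this section we shall prove:

\begin{prop}\label{Bound}
There are constants $p_1$ and $c$ such that $P^2\le c$ for every Zariski pair in
characteristic $p\ge p_1$.
\end{prop}

Throughout we assume that $P^2$ is larger than a suitable constant. Since $N^2$ is
bounded, $L^2>0$ and Corollary~\ref{MostlyRadial} applies. Let $B$ be the set of
singular points which are not radial. Let $W$ be the scheme of length $w$ defined
by the ideals $I_q$, $q\in B$.

\subsection{A Differential Operator}

The foliation is a section $\xi$ of $T_X\otimes L$. Call a first order differential
operator
\[
\cP:T_X\otimes L\longrightarrow\cE\otimes L
\]
\textbf{special} if its symbol
$\Omega_X\otimes T_X\otimes L=\End(T_X)\otimes L\to\cE\otimes L$ is the projection
onto the traceless part. Special operators exist locally and form a torsor under
$\Omega_X\otimes\cE$.

\begin{lemma}\label{Operator}
There are a bounded number $c_1$ and an effective divisor $\Gamma_0$ with
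$P\cdot\Gamma_0\le c_1$ such that on $X-(\Gamma_0\cup B)$ there is a special
operator with $\cP(\xi)=0$.
\end{lemma}

\begin{proof}
Contraction with $\xi$ gives a map $\Omega_X\otimes\cE\to L\otimes\cE$. Its kernel
is $\cV=L^{-1}\otimes\cE$, and near a point $q$ its image is
$I_q\cdot L\otimes\cE$. At a radial point the value of $\cP(\xi)$ is the traceless
part of the linear part of $\xi$, which is zero. So on $X-B$ special operators
killing $\xi$ exist locally. They form a torsor under $\cV$, with class
$\eta\in H^1(X-B,\cV)$.

The induced torsor under $\Omega_X\otimes\cE$ extends over $B$. Hence the boundary
of $\eta$ in $H^2_B(\cV)$ maps to zero in $H^2_B(\Omega_X\otimes\cE)$. Near $q$ the
map $L^{-1}\to\Omega_X$ is given by two generators of $I_q$. So this boundary is
killed by $I_W$, which means that it lies in
$\Ext^2(\cO_W,\cV)\subset H^2_B(\cV)$. Comparing the long exact sequences, we see
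that $\eta$ comes from $\Ext^1(I_W,\cV)$. In other words, it is the restriction to
$X-B$ of an extension
\[
0\to\cE\to V\to L\otimes I_W\to0 .
\]
We show that this extension splits outside a divisor of small degree.

Let $H$ be the sum of $P$ and a very small ample $\Q$-divisor, and put
$\Lambda=L\cdot H$. Refine the Harder--Narasimhan filtration of $V$ to one with
torsion-free stable quotients $\cQ_i$, of ranks $r_i$ and slopes
$m_1\ge m_2\ge\cdots$. Then $\sum r_im_i=\Lambda$, and all $m_i\ge0$ by
Lemma~\ref{Semistable}. A stable sheaf is simple, so by Riemann--Roch and Serre
duality
\[
2r_i\ch_2(\cQ_i)-c_1(\cQ_i)^2+2r_i^2=\chi(\cQ_i,\cQ_i)\le2 .
\]
With the Hodge index theorem this gives $2\ch_2(\cQ_i)\le r_im_i^2/H^2$. As
$\ch_2(\cE)=-96$, summation yields
\[
L^2-2w-192=2\ch_2(V)\le m_1\Lambda/H^2 .
\]
Both $\Lambda$ and $H^2$ are arbitrarily close to $P^2=L^2-N^2$. Therefore
\[
m_1\ge\Lambda-c_1,\qquad c_1:=2w+193-N^2 .
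\]
For $P^2$ large we get $m_1>\Lambda/2$, and hence $r_1=1$. Since $\cE$ is
semistable of slope zero, $\cQ_1\subset V$ injects into $L\otimes I_W$. So its
double dual is $L(-\Gamma_0)$ with $\Gamma_0$ effective, and
$P\cdot\Gamma_0\le H\cdot\Gamma_0\le c_1$. Outside $\Gamma_0\cup B$ it splits the
extension.
\end{proof}

\subsection{Prolongation}

The next lemma is a version of the classical prolongation of an overdetermined
system, as used for instance in projective differential geometry. We include the
proof to make it clear that it works in characteristic $p$.

\begin{lemma}\label{Connection}
Suppose that on an open set $U\subset X$ there is a special operator with
$\cP(\xi)=0$. Then $L^{\otimes3}|_U$ has a connection whose curvature vanishes at
every radial point of $U$.
\end{lemma}

\begin{proof}
We work on $U$ and put $M=T_X\otimes L$. The operator is a surjective linear map on
the jet bundle $J^1M$. Its kernel is an extension
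\[
0\to L\to\cT\to M\to0,\qquad\theta\mapsto\bar\theta,
\]
where $L$ is the subbundle of scalars in $\Omega_X\otimes M=\End(T_X)\otimes L$.
Note that $\det\cT=L^{\otimes3}$.

Let $\cD:J^1M\to\Omega_X\otimes M$ be the Spencer operator, given by
$\cD(h\,j^1u)=dh\otimes u$. It satisfies
$\cD(h\theta)=dh\otimes\bar\theta+h\,\cD\theta$, and it is minus the identity on
$\Omega_X\otimes M$. Define
\[
\cD':\Omega_X\otimes\cT\to\Omega_X^2\otimes M,\qquad
\alpha\otimes\theta\mapsto d\alpha\otimes\bar\theta-\alpha\wedge\cD\theta .
\]
On $\Omega_X\otimes L$ this is the linear map
$\alpha\otimes l\mapsto(\alpha\wedge\mathrm{id}_{T_X})\otimes l$, which is an
isomorphism onto $\Omega_X^2\otimes M$.

Consider the connections $\nabla$ on $\cT$ whose projection to $\Omega_X\otimes M$
is $\cD$. They exist locally, and two of them differ by a linear map
$\cT\to\Omega_X\otimes L$. For such a connection the projection of the curvature to
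$\Omega^2_X\otimes M$ is the linear map $\cD'\circ\nabla$. So locally, and hence
globally, there is exactly one of them with $\cD'\circ\nabla=0$. Its curvature
takes values in $\Omega^2_X\otimes L$.

Since $\cP(\xi)=0$, the jet $\theta=j^1\xi$ is a section of $\cT$. From
$\cD\theta=0$ we get $\nabla\theta\in\Omega_X\otimes L$, and then
$\cD'\nabla\theta=0$ gives $\nabla\theta=0$. So the curvature kills $\theta$. At a
radial point $\theta$ spans the fiber of $L\subset\cT$. There the curvature is thus
nilpotent, and its trace vanishes. We take the induced connection on $\det\cT$.
\end{proof}

\subsection{Proof of Proposition~\ref{Bound}}

Call an irreducible curve $C$ \emph{small} if $P\cdot C\le c_1$. The components of
$N$ and of $\Gamma_0$ are small. We distinguish two cases.

\medskip\noindent
\emph{Case 1: some finite set of small curves is not negative definite.} A minimal
such set has at most $22$ members. It contains a curve of nonnegative square, or
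two $(-2)$-curves with intersection number at least $2$, or an extended Dynkin
diagram. So it supports a nonzero effective nef divisor with coefficients at most
$6$. This divisor has bounded degree on $P$. As $P^2$ is large, its square is zero
by the Hodge index theorem. Hence there is an elliptic fibration with fiber $F$
such that $d=P\cdot F>0$ is bounded.

Put $t=P^2/2d$, and let $C$ be an irreducible curve with $C\cdot F\ge1$. Both
$P-tF$ and $C+F$ lie in the closure of the positive cone. Therefore
$(P-tF)\cdot(C+F)\ge0$, and so $P\cdot C\ge t-d>c_1$. Thus all small curves are
vertical. It follows that $L\cdot F=d$, and that a general fiber avoids
$\Gamma_0\cup B$. By Lemmas~\ref{Operator} and \ref{Connection}, $L^{\otimes3}$ has
a connection on this fiber. Then $p$ divides $3d$, so $p$ is bounded.

\medskip\noindent
\emph{Case 2: the small curves form a negative definite configuration $\Gamma$.}
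For its components $R$ the numbers $L\cdot R=P\cdot R+N\cdot R$ are bounded. By
\eqref{eqn:OnR} the number of singular points on $\Gamma$ is bounded. Since there
are $L^2+24-w$ radial points, one of them lies in $U=X-(\Gamma\cup B)$.

Consider the connection on $L^{\otimes3}|_U$ given by the two lemmas. Its curvature
is a constant multiple of $\omega$, as all regular functions on $U$ are constant.
It vanishes at a radial point, so it is zero. The $p$-curvature of this flat line
bundle is a $1$-form on the Frobenius twist of $U$, and it vanishes by (K2). By
Cartier descent \cite[Theorem 5.1]{Katz} the bundle $L^{\otimes3}|_U$ is a $p$-th
power. So $3L-pL_0$ is supported on $\Gamma$ for some $L_0\in\NS(X)$.

Let a bar denote the orthogonal projection to $\Gamma^\perp$. Then
$3\bar P=3\bar L=p\bar L_0$. The number $\bar L_0^2$ is positive, and its
denominator divides the discriminant of $\Gamma$. Hence $9\bar P^2\ge2^{-21}p^2$.
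On the other hand $\bar P^2-L^2$ is bounded, and $L^2\le24p+10^6$ by
Corollary~\ref{MostlyRadial}. So $p$ is bounded in this case as well.
\qed

\section{Passage to Characteristic Zero; Proof of Theorem~\ref{Main}}\label{sec:Zero}

\subsection{A Bounded Family}

It remains to treat the Zariski pairs with $p\ge p_1$ and $0<P^2\le c$. Choose a
bounded $m>0$ such that $H=mP$ is integral. The curves orthogonal to $H$ form a
negative definite configuration containing $\Supp N$. Let $\Theta$ be an integral
combination of them which is negative on each of them and depends only on the
Dynkin type. For any other $(-2)$-curve $R$, the Cauchy--Schwarz inequality in
$H^\perp$ gives
\[
|\Theta\cdot R|\le\sqrt{3|\Theta^2|}\;H\cdot R .
\]
So $A=3(lH-\Theta)$ is very ample for some bounded $l$. The numbers $A^2$,
$A\cdot L$ and $L^2$ are bounded. By Riemann--Roch there is a fixed $m'>0$ such
that $m'L-A$ is effective.

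All these pairs therefore give points of a single scheme $Q$ of finite type over
$\Z$, namely a relative Quot scheme of the tangent bundle over a finite union of
Hilbert schemes of K3 surfaces. Let $Q_0\subset Q$ be the set of these points.

\begin{prop}\label{Rigid}
Let $\mathcal T\subset Q$ be an integral closed subscheme which dominates
$\Spec\Z$ and in which $Q_0\cap\mathcal T$ is dense. Then the K3 surface over the
geometric generic point of $\mathcal T$ is defined over $\bar\Q$.
\end{prop}

Granting this, we can finish.

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $\mathcal T$ be an irreducible component of the closure of $Q_0$. Either it
lies over a single prime, or Proposition~\ref{Rigid} applies. In the second case we
spread out the K3 surface over $\bar\Q$ and the isomorphism with the generic fiber.
Over a nonempty open subset of $\mathcal T$, all geometric fibers are then
geometric fibers of one smooth projective family over some $\cO_{\mathbb K}[1/n]$.
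Remove this open subset from $Q_0$ and continue by Noetherian induction. We end up
with finitely many primes and finitely many families. Take $p_0\ge\max(p_1,29)$
larger than these primes. Then the pairs with $P^2>0$ fall under case 3, and the
others are covered by Propositions~\ref{CaseZero} and \ref{CaseElliptic}.
\end{proof}

\subsection{Complex Foliations Which Are Not of General Type}

A singular point of a foliation on a complex surface is \textbf{reduced} if the
eigenvalues $\alpha,\beta$ of its linear part satisfy $u\alpha\ne u'\beta$ for all
positive integers $u,u'$. By Seidenberg's theorem all singular points become
reduced after finitely many blow-ups. We shall use the following classification
\cite{Me,McQ,Br}; see also the table in \cite[\S3]{FP}. Rational fibrations and
Riccati foliations are missing from our list because they live on uniruled
surfaces.

\begin{thm*}[Brunella, McQuillan, Mendes]
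Let $\cF$ be a foliation with reduced singularities on a smooth complex projective
surface which is not uniruled. If $K_\cF$ is not big, then $\cF$ is birationally
equivalent to one of the following:
\begin{itemize}
\item[(a)] the quotient, by a finite cyclic group, of a foliation generated by a
global vector field on a smooth projective surface;
\item[(b)] an elliptic fibration, or a foliation transverse to the general fiber of
an elliptic fibration;
\item[(c)] an isotrivial fibration of genus at least $2$;
\item[(d)] one of the two tautological foliations on the quotient of the bidisc by
an irreducible lattice.
\end{itemize}
\end{thm*}

\subsection{Proof of Proposition~\ref{Rigid}}

Embed an algebraic closure of the function field of $\mathcal T$ into $\C$. We
obtain a foliated complex K3 surface $(X,\cF)$. Its class $L=K_\cF$ is big, since
$m'L-A$ is effective by semicontinuity. Any finite amount of data attached to
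$(X,\cF)$ spreads out over an integral scheme of finite type dominating
$\mathcal T$. By density, every nonempty open subset of that scheme has geometric
points of arbitrarily large characteristic at which the fiber is a Zariski pair. We
refer to this as \emph{specializing}.

We show that $X$ belongs to a countable set of isomorphism classes which does not
depend on the embedding. This suffices. Indeed, a polarized K3 surface whose moduli
point is not algebraic has uncountably many conjugates, while each K3 surface has
only countably many polarizations.

\subsubsection{The foliation is not of general type}

Let $S\to X$ be a sequence of blow-ups after which there are $b$ singular points,
all reduced. Suppose that $K_\cF$ is big on $S$, and write it as the sum of an
ample $\Q$-divisor $A'$ and an effective one. Choose $e\ge3$ with $2b/e<A'^2$.
Specialize in such a way that these data persist, and that $u\alpha\neq u'\beta$
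still holds at each singular point for $0<u,u'<e$.

At such a point the specialized foliation is generated in formal coordinates by
$D=\alpha x\partial_x+\beta y\partial_y$. By \eqref{eqn:Basic2} we have $a(v)\le1$
for all $v$. Suppose that $a(v)=1$, and let $\tau$ be a uniformizer for $v$. Then
$Dh/h\equiv v(h)\,D\tau/\tau$ modulo $\tau$ for every $h\ne0$. Taking $h=x,y$ gives
$v(y)\alpha=v(x)\beta$ in $k$, and hence $v(xy)\ge e$.

So $1/e$ times the divisor of the ideal $(x^e,xy,y^e)$ is admissible. This ideal
has multiplicity $2e$, so the divisor has square $-2/e$. Lemma~\ref{Volume} now
gives $A'^2\le2b/e$, a contradiction. Thus one of the cases (a)--(d) holds.

\subsubsection{Cases (a) and (b) do not occur}

In case (b) the surface $X$ carries a pencil of curves of genus one. By adjunction
on a resolution, the pencil has no base points. Its general member $F$ is a leaf or
is transverse to $\cF$. In both cases $L\cdot F=0$, which is impossible since $L$
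is big.

In case (a), $X$ is birational to $Y/G$, where $Y$ carries a vector field and is
not uniruled. We may assume that $Y$ is minimal. Its connected automorphism group
is an abelian variety. If this has dimension one, the leaves are elliptic curves
and we are in case (b). Otherwise $Y$ is an abelian surface. Then $G$ preserves the
$2$-form, so $X$ is the minimal resolution of the rational double points of $Y/G$.
A multiple of $L$ is supported on the exceptional curves, and again $L$ is not big.

\subsubsection{Cases (c) and (d)}

Irreducible lattices in $\mathrm{PSL}_2(\mathbb R)^2$ are arithmetic \cite{Mar}, so
they form countably many conjugacy classes. Birational K3 surfaces are isomorphic.
Hence case (d) gives countably many surfaces.

In case (c), $X$ is birational to $(C\times C')/G$, where the finite group $G$ acts
on both curves and the leaves are the images of the curves
$C\times\{\text{point}\}$. Let $\chi$ and $\chi'$ be the characters of $G$ on
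$H^{1,0}(C)$ and $H^{1,0}(C')$. Specialize to a characteristic $p$ which does not
divide $|G|$. The quotient by the foliation is then birational to
$(C^{(p)}\times C')/G$, where $C^{(p)}$ is the Frobenius twist. This surface is
rational and the action is tame, so $C^{(p)}\times C'$ has no invariant $2$-form.
The Brauer character of $G$ on the $1$-forms of $C^{(p)}$ is the Galois conjugate
$\chi^\gamma(g)=\chi(g^p)$. We conclude that
\begin{equation}\label{eqn:Char}
\langle\chi^\gamma\chi',1\rangle=0,\qquad\text{and hence also}\qquad
\langle\chi\,(\chi')^{\gamma^{-1}},1\rangle=0 .
\end{equation}

We return to $\C$. Let $\rho$ be an irreducible character which occurs in
$H^1(C,\C)$ and whose dual $\bar\rho$ occurs in $H^1(C',\C)$. The character
$\chi+\bar\chi$ of $H^1(C,\C)$ is rational, so it equals
$\chi^\gamma+\bar\chi^\gamma$. Therefore one of $\rho,\bar\rho$ occurs in
$\chi^\gamma$. By \eqref{eqn:Char}, one of them does not occur in $\chi'$. This
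means that the isotypic component $H^1(C',\C)_{\bar\rho}$ is of pure Hodge type.
The second equation in \eqref{eqn:Char} shows in the same way that
$H^1(C,\C)_\rho$ is of pure Hodge type.

Consequently each summand of
\[
\bigl(H^1(C,\C)\otimes H^1(C',\C)\bigr)^G
=\bigoplus_\rho\bigl(H^1(C,\C)_\rho\otimes H^1(C',\C)_{\bar\rho}\bigr)^G
\]
is of pure Hodge type. These summands are defined over $\bar\Q$, and the rational
transcendental Hodge structure of $X$ embeds in the left hand side. So the line
$H^{2,0}(X)$ is spanned by a vector in $H^2(X,\bar\Q)$. By the Torelli theorem
there are only countably many such K3 surfaces. This concludes the proof of
Proposition~\ref{Rigid}, and of Theorem~\ref{Main}. \qed

\begin{rmq}
Case 3 of Theorem~\ref{Main} cannot be omitted, because of the Zariski K3 surfaces
with $\sigma=3$ in \cite[Theorem 1.4]{KS}. The proof shows that the surfaces
$\cX_i$ can be chosen among quotients of products of curves with algebraic period
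point and quotients of the bidisc. It would be interesting to list those which
occur, and thereby to find all $p$ for which the K3 surface with $\sigma=1$ is a
Zariski surface.
\end{rmq}

\end{document}
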